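\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,esint}
\usepackage{indentfirst}

\newcommand{\rd}{\,\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\supp{\textnormal{supp\,}}
\def\dist{\textnormal{dist}}
\def\loc{\textnormal{loc}}

\begin{document}

\title{Energy minimizers with weaker than Newtonian repulsion: classification of homogeneous blow-ups and absence of corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the boundary of the support of interaction energy minimizers in $\R^d$ with repulsive potential $-|x|^b/b$, $2-d<b<4-d$, in an arbitrary $C^4$ external field. The generated potential solves an obstacle problem for $(-\Delta)^s$ with $1<s<2$, which has no comparison principle. We classify its homogeneous solutions of degree below $2s$, for all such $s$ and in every dimension. Apart from quadratic forms, only the degrees $s+1$, $2s-1$ and $s+\frac12$ are possible. We deduce that the support cannot have a corner, an edge or a conical tip where the density does not vanish. At such a point, a tangent cone which is neither the whole space nor contained in a hyperplane must be a half-space. The boundary is then $C^{1,\beta}$, and the density blows up like the distance to the boundary to the power $-\frac{b+d-2}{2}$. No symmetry is assumed. The existence of tangent cones is not proved.
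\end{abstract}

\section{Introduction}

Let $d\ge2$. This paper concerns the interaction energy
\begin{equation}
\cE[\rho]=\frac12\int_{\R^d}(\cW*\rho)(x)\rd\rho(x)+\int_{\R^d}\cU(x)\rd\rho(x)
\end{equation}
of a compactly supported probability measure $\rho$, where
\begin{equation}
\cW(x)=-\frac{|x|^b}{b},\quad 2-d<b<4-d,\qquad \cU\in C^4(\R^d).
\end{equation}
When $b=0$ we take $\cW=-\ln|x|$. We write
\begin{equation}
s=\frac{b+d}{2}\in(1,2),\qquad \sigma=s-1\in(0,1),\qquad S=\supp\rho .
\end{equation}

\begin{proposition}
A minimizer $\rho$ of $\cE$ satisfies, for some constant $C_0$,
\begin{equation}\label{EL}
\cW*\rho+\cU=C_0\quad\textnormal{on }S,\qquad \cW*\rho+\cU\ge C_0\quad\textnormal{on }\R^d .
\end{equation}
\end{proposition}

\begin{proof}
The usual variations (see \cite[Theorem 4]{BCLR}) give $\le$ on $S$ and $\ge$ almost everywhere. Since $\cW*\rho$ is superharmonic, it is the limit of its averages at every point. Hence $\ge$ holds everywhere.
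\end{proof}

We will use \eqref{EL} only near the point under study. The results therefore also apply to minimizers for attractive-repulsive potentials $\cW+\cW_1$ with $\cW_1\in C^4$ even, such as $\frac{|x|^a}{a}-\frac{|x|^b}{b}$ with $a\ge4$. One takes $\cU=\cW_1*\rho$.

A \emph{blow-up} of $S$ at $x_0$ is a limit of $(S-x_0)/r_k$, in the local Hausdorff sense, along a sequence $r_k\to0$. A \emph{cone} is a closed set invariant under all dilations $x\mapsto tx$, $t>0$. Our main theorem is as follows.

\begin{theorem}\label{thm_main}
Let $2-d<b<4-d$, let $x_0\in\partial S$, and assume \eqref{EL} near $x_0$. Assume that every blow-up of $S$ at $x_0$ is a cone which is different from $\R^d$ and is not contained in a hyperplane. Then exactly one of the following holds.
\begin{enumerate}
\item The density vanishes at $x_0$, that is, $\rho(B_r(x_0))=o(r^d)$ as $r\to0$.
\item For every $0<\beta<\sigma$ there is a neighborhood of $x_0$ in which $S$ is the region below a $C^{1,\beta}$ graph, $\rho$ is a locally integrable function, and
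\begin{equation}
\rho(x)\cdot\dist(x,\partial S)^{\frac{b+d-2}{2}}
\end{equation}
extends to a continuous and strictly positive function on $S$.
\end{enumerate}
\end{theorem}

The hypothesis holds at every boundary point of a convex body, and at every vertex or edge point of a curvilinear polyhedron. In particular:

\begin{corollary}
Assume \eqref{EL}. If $S$ is a convex body on which $\rho$ is bounded below by a positive multiple of Lebesgue measure, then $\partial S$ is $C^{1,\beta}$ for every $\beta<\sigma$, and $\rho$ is comparable to $\dist(\cdot,\partial S)^{-\sigma}$ near $\partial S$.
\end{corollary}

The first alternative cannot be dropped. Any smooth compactly supported probability density satisfies \eqref{EL} with $\cU=-\cW*\rho$, whatever the shape of its support. Cones contained in a hyperplane also occur, for instance for minimizers supported on a sphere \cite{FM,CMSVW}.

Theorem \ref{thm_main} rests on the following classification, which has no geometric hypothesis.

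\begin{theorem}\label{thm_hom}
Let $1<s<2$. Let $u\not\equiv0$ be continuous, nonnegative and homogeneous of degree $\kappa\in(0,2s)$ on $\R^d$. Assume that $\mu=(-\Delta)^su$ is a positive measure and that $u=0$ on $\supp\mu$. Then, up to an orthogonal transformation and a positive factor, one of the following holds.
\begin{enumerate}
\item $\kappa=2$ and $u$ is a quadratic form.
\item $\kappa=s+1$ and $u=(x_d)_+^{s+1}$.
\item $s>\frac32$, $\kappa=2s-1$ and $u=|x_d|^{2s-1}$.
\item $s>\frac32$, $\kappa=s+\frac12$, $u=(x_1)_+^{s+1/2}$ on $\{x_d=0\}$, and
\[
\supp\mu=\{u=0\}=\{x_1\le0,\ x_d=0\}.
\]
\end{enumerate}
\end{theorem}

One question remains open. We do not prove that the blow-ups of $S$ are always cones, because we know no monotonicity formula for this problem. Spiralling boundary points, for example, are not excluded.

Unless stated otherwise, $c,C,m$ denote positive constants which depend only on $d$, $s$ and the growth exponents in use, and which may change between lines. We write $B_r=B_r(0)$.

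\subsection{Motivation of this paper}

Damelin and Shu \cite{DS} treated $d=1$, $1<b<2$ and $\cU=x^4/4$. They proved that the minimizer is supported on two intervals and that its density blows up with the exponent $\frac{b-1}{2}$ at the endpoints. Their aim was to understand supports in $\R^d$ when the repulsion is weaker than Newtonian. For quartic attraction they expect an annulus when $\frac{d}{d+1}<b+d-2<\frac{2d}{d+1}$, a range contained in ours.

On the line, or under radial symmetry, the shape of the edge is not an issue. The same is true of the known explicit minimizers, such as those in \cite{CS,FM}. For a general field the edge is a free boundary, and one first has to ask what it looks like at small scales. Theorem \ref{thm_hom} lists the possible self-similar profiles. Theorem \ref{thm_main} extends the edge behavior found in \cite{DS} to every dimension, without symmetry.

\subsection{Obstacle problems of higher order}

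For $b\le2-d$, Carrillo, Delgadino and Mellet \cite{CDM} reduced \eqref{EL} to the obstacle problem for $(-\Delta)^s$ with $s\le1$. There the free boundary is described by the work of Caffarelli \cite{Caf} and of Caffarelli, Salsa and Silvestre \cite{CSS}. These theories depend on the maximum principle, which gives the convexity of blow-ups. It is pointed out in \cite{CDM} that weaker repulsion leads to obstacle problems of higher order, whose theory is far less developed.

For the biharmonic obstacle problem, $C^{1,1}$ regularity goes back to Frehse \cite{Fre}; see also \cite{CF}. Aleksanyan \cite{Ale} proved that its free boundary is $C^{1,\alpha}$ if the solution is almost one-dimensional and the non-coincidence set is non-tangentially accessible. For $1<s<2$, Danielli, Haj Ali and Petrosyan \cite{DHP} proved $C^{1,1}_\loc$ and $H^{1+s}_\loc$ regularity of the solution. We have found no classification of blow-ups and no regularity theorem for the free boundary in this range in the literature.

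\subsection{Sketch of proof and outline of the paper}

Section \ref{sec_red} rewrites \eqref{EL} as an obstacle problem. As in \cite{DS}, taking the Laplacian leads to a Riesz kernel for which the maximum principle holds. Section \ref{sec_en} contains an energy estimate and a Liouville lemma in a half-space.

Theorem \ref{thm_hom} is proved in Section \ref{sec_hom}. We first show that $\Delta u\ge0$. Then $\Delta u$ is a ground state for a quadratic form of order $2\sigma$ on the sphere, and we test this form with the entries of $D^2u$. This gives an inequality $\mathcal D(e)\ge0$ for each direction $e$. An expansion in spherical harmonics gives the opposite inequality for all $e$ in some hyperplane, unless $\mu$ itself lies in a hyperplane. The equality case forces $u$ to be one-dimensional. Testing a lower order form with derivatives of a solution is in the spirit of Payne's comparison of buckling and membrane eigenvalues \cite{Pay}. The ground state representation we use is of the kind found in \cite{FLS}.

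Section \ref{sec_flat} proves by compactness that flat free boundaries are $C^{1,\beta}$. Section \ref{sec_main} proves Theorem \ref{thm_main}. There we choose the blow-up scales as in \cite{CRS}. In place of a monotonicity formula, we use the fact that the solutions attached to a fixed cone can be averaged over dilations.

\section{Reduction to an obstacle problem}\label{sec_red}

Denote $L=(-\Delta)^s$ and $g=-\Delta\cW=2\sigma|x|^{2\sigma-d}$. Then $|D^2\cW|\le Cg$, and
\begin{equation}
L\cW=(-\Delta)^\sigma g=\gamma\delta_0
\end{equation}
for some $\gamma>0$. The operator $L$ acts on the space $\cL$ of functions with
\[
\|v\|_\cL=\int_{\R^d}|v|(1+|x|)^{-d-2s}\rd x<\infty .
\]
Since $1<s<2$, its kernel is positive off the diagonal:
\begin{equation}\label{kernel}
Lv(x)=c_*\int_{\R^d}\frac{v(y)}{|x-y|^{d+2s}}\rd y\quad\textnormal{for }x\notin\supp v,\qquad c_*>0 .
\end{equation}
The one-dimensional Fourier transform gives
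\begin{equation}\label{half}
L(x_d)_+^{1+s}=c_s|x_d|^{-\sigma}\chi_{\{x_d<0\}},\qquad c_s=\frac{\Gamma(2+s)}{\Gamma(2-s)}>0 .
\end{equation}
For $0<\kappa<2s$ we also use the stronger norm
\[
\|v\|_\kappa=\sup_{R\ge1}R^{-\kappa}\Big(\fint_{B_R}v^2\Big)^{1/2}.
\]

We will need Frostman's maximum principle \cite[Theorem 1.10]{Lan}. It states that if $\nu\ge0$ is compactly supported and $g*\nu\le N$ on $\supp\nu$, then $g*\nu\le N$ on $\R^d$. The $C^{1,1}$ estimate in the next lemma is known \cite{Fre,DHP}, but we need the pointwise information that comes with its proof.

\begin{lemma}\label{lem_reg}
Let $\nu$ be a finite positive measure with compact support, $\Omega$ an open set and $h\in C^2(\Omega)$. Assume that $u=\cW*\nu+h$ is nonnegative in $\Omega$ and vanishes on $\Omega\cap\supp\nu$. Then:
\begin{enumerate}
\item $g*\nu$ is locally bounded in $\Omega$, and $u\in C^{1,1}_\loc(\Omega)$. The local bounds for $g*\nu$ and $D^2u$ are linear in $\nu(\R^d)$ and $\|D^2h\|_{L^\infty}$.
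\item Every $x\in\Omega$ is a Lebesgue point of $D^2u=D^2\cW*\nu+D^2h$, and $u$ has a second order Taylor expansion at $x$. In particular $D^2u\ge0$ on $\Omega\cap\supp\nu$.
\item $\liminf_{x\to x_0}\Delta u(x)\ge0$ for every $x_0\in\Omega\cap\supp\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Item 1}: Let $x\in\Omega\cap\supp\nu$. The quotients
\[
r^{-2}\Big(\cW(x-y)-\fint_{B_r(x)}\cW(\cdot-y)\Big)
\]
are nonnegative and tend to $g(x-y)/(2d+4)$ as $r\to0$. Since $\fint_{B_r(x)}u\ge0=u(x)$, Fatou's lemma gives $(g*\nu)(x)\le\Delta h(x)$. Now apply the maximum principle to the restriction of $\nu$ to a ball $B\Subset\Omega$, and use $|D^2\cW|\le Cg$.

{\bf Item 2}: Let $\nu_\delta$ be the restriction of $\nu$ to $B_\delta(x)$. Near $x$, $D^2u$ is the sum of $D^2\cW*\nu_\delta$ and a continuous function. The average of $g(\cdot-y)$ over any ball centered at $x$ is at most $Cg(x-y)$. Hence
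\[
\limsup_{r\to0}\fint_{B_r(x)}|D^2u-D^2u(x)|\le C(g*\nu_\delta)(x),
\]
and the right side tends to $0$ with $\delta$. The Taylor expansion follows, because the second order rescalings of $u$ at $x$ are bounded in $C^{1,1}$ and their Hessians converge in $L^1_\loc$ to $D^2u(x)$.

{\bf Item 3}: Center the balls at $x_0$. The function $w_\delta=\Delta u+g*\nu_\delta$ is continuous in $B_\delta(x_0)$. Let $\delta'<\delta$. On $\supp\nu_{\delta'}$ we have $\Delta u\ge0$, so $g*\nu_{\delta'}\le\sup_{B_{\delta'}(x_0)}w_\delta$ there, and therefore everywhere. Writing $\Delta u=w_\delta-g*\nu_{\delta'}-g*(\nu_\delta-\nu_{\delta'})$, we obtain
\[
\liminf_{x\to x_0}\Delta u(x)\ge w_\delta(x_0)-\sup_{B_{\delta'}(x_0)}w_\delta-(g*\nu_\delta)(x_0).
\]
Let $\delta'\to0$ and then $\delta\to0$.
\end{proof}

We call a continuous nonnegative function $u\in\cL$ a \emph{solution in $\Omega$ with forcing $f$} if $f$ is bounded and continuous in $\Omega$, and
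\begin{equation}\label{obs}
Lu=\mu+f\quad\textnormal{in }\Omega,\qquad \mu\ge0,\qquad u=0\quad\textnormal{on }\supp\mu .
\end{equation}
A \emph{global solution} is a solution in $\R^d$ with $f=0$.

Suppose \eqref{EL} holds near $x_0$, and let $\chi$ be a smooth cutoff supported there and equal to $1$ near $x_0$. By Lemma \ref{lem_reg},
\begin{equation}\label{cut}
u=\chi\cdot(\cW*\rho+\cU-C_0)
\end{equation}
is a solution in a ball around $x_0$. Its measure is $\mu=\gamma\rho$, and its forcing is $f=L(\chi(\cU-C_0))-L((1-\chi)\,\cW*\rho)$.

\begin{lemma}\label{lem_sol}
Let $u$ be a solution in $B_4$, and let $\nu$ be the restriction of $\gamma^{-1}\mu$ to $B_3$. Then $u=\cW*\nu+h$ in $B_3$, with $h\in C^2(B_3)$, and $h$ is smooth if $f=0$. Moreover,
\begin{equation}
\mu(B_3)+\|u\|_{C^{1,1}(B_1)}\le C(\|u\|_\cL+\|f\|_{L^\infty}).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{obs} with a bump function bounds $\mu(B_3)$. The function $h=u-\cW*\nu$ satisfies $Lh=f$ in $B_3$. The potential $\gamma^{-1}\cW*(f\chi_{B_3})$ is $C^2$, since $D^2\cW$ is locally integrable. Its difference from $h$ is annihilated by $L$ in $B_3$, so it is smooth there, with interior bounds in terms of its norm in $\cL$. The identity $u=\cW*\nu+h$ holds at every point, because both sides are limits of their averages. Now apply Lemma \ref{lem_reg}.
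\end{proof}

Consequently, consider solutions in balls exhausting $\R^d$ which are bounded in $\|\cdot\|_\kappa$ for some $\kappa<2s$, and whose forcings tend to $0$ uniformly. A subsequence converges in $C^1_\loc$ to a global solution, and the measures converge weakly.

\section{An energy estimate and a Liouville lemma}\label{sec_en}

Given concentric balls of radii $t<t'$, an \emph{adapted pair} consists of smooth cutoffs $0\le\phi\le\psi\le1$ with the following properties. We have $\phi=1$ on the smaller ball, $\psi=1$ within distance $(t'-t)/4$ of $\supp\phi$, and $\psi$ is supported in the larger ball. Their derivatives of order $j$ are $O((t'-t)^{-j})$.

\begin{lemma}\label{lem_cac}
Let $v\in H^s(\R^d)$.
\begin{enumerate}
\item For real $\phi\in C_c^\infty(\R^d)$,
\begin{equation}\label{cac}
c\|\phi v\|_{H^s}^2\le\langle Lv,\phi^2v\rangle+C\|\phi\|_{H^{d+4}}^2\|v\|_{H^\sigma}^2 .
\end{equation}
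\item If $\langle Lv,\phi^2v\rangle\le N\int\phi^2|v|$ for all real $\phi\in C_c^\infty(B_2)$, where $N\ge0$, then $\|v\|_{H^s(B_1)}\le C(N+\|v\|_{L^2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Item 1}: We have $\langle Lv,\phi^2v\rangle=\langle L(\phi v),\phi v\rangle-\langle[L,\phi]v,\phi v\rangle$. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$,
\[
\big||\xi|^{2s}-|\zeta|^{2s}\big|\le C\langle\xi-\zeta\rangle^4\langle\xi\rangle^s\langle\zeta\rangle^\sigma .
\]
So the commutator term is at most $C\|\phi\|_{H^{d+4}}\|v\|_{H^\sigma}\|\phi v\|_{H^s}$. Young's inequality gives \eqref{cac}.

{\bf Item 2}: Put $N'=N+\|v\|_{L^2}$, and take an adapted pair for $1\le t<t'\le2$. By \eqref{kernel}, $|L((1-\psi)v)|\le C(t'-t)^{-m}N'$ on $\supp\phi$. Apply \eqref{cac} to $\psi v$, and interpolate $H^\sigma$ between $L^2$ and $H^1$. After enlarging $m$, this gives
\[
\|v\|_{H^s(B_t)}^2\le\tfrac12\|v\|_{H^s(B_{t'})}^2+C(t'-t)^{-m}N'^2 .
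\]
The conclusion follows from the standard iteration lemma \cite[Lemma 6.1]{Giu}.
\end{proof}

\begin{lemma}\label{lem_lio}
Let $d\ge1$, $v\in H^s_\loc(\R^d)$ and $\|v\|_\kappa<\infty$ for some $\kappa<2s$. If $v=0$ in $\{x_d<0\}$ and $Lv=0$ in $\{x_d>0\}$, then
\begin{equation}
v=(x_d)_+^s(c_0+c_1x_1+\dots+c_dx_d)
\end{equation}
for some real numbers $c_0,\dots,c_d$.
\end{lemma}

\begin{proof}
First let $d=1$. The distributions $Y_\alpha=x_+^{\alpha-1}/\Gamma(\alpha)$, $\alpha\in\R$, form a convolution group, with Fourier transforms $(i\xi+0)^{-\alpha}$. For $\varphi\in C_c^\infty(0,\infty)$ put $\psi=Y_s*\varphi^{(8)}$. This function is smooth and supported in $(0,\infty)$, and it decays together with its derivatives like $x^{-7}$. By truncation it is an admissible test function, so $\int vL\psi=0$.

Since $|\xi|^{2s}=(i\xi)^s(-i\xi)^s$, $L\psi$ is the convolution of $\varphi^{(8)}$ with the reflection of $Y_{-s}$. Hence $\langle Y_{-s}*v,\varphi^{(8)}\rangle=0$, and $Y_{-s}*v$ is a polynomial on $(0,\infty)$. It vanishes on $(-\infty,0)$, and it belongs to $L^2_\loc$ because $v\in H^s_\loc$. Convolving with $Y_s$, we find that $v$ is a combination of $x_+^s,x_+^{s+1},\dots$. As $\kappa<s+2$, only the first two terms can appear.

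Now let $d\ge2$, and take $\chi\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Then $|L(\chi v)|\le C\|v\|_\cL$ in $B_2\cap\{x_d>0\}$. For $\phi\in C_c^\infty(B_2)$, the function $\phi^2v$ is an $H^s$-limit of test functions supported in that set. Lemma \ref{lem_cac} therefore gives
\begin{equation}\label{lin}
\|v\|_{H^s(B_1)}\le C(\|v\|_{L^2(B_4)}+\|v\|_\cL).
\end{equation}

Say that $v$ has growth $k$ if $\|v\|_{L^2(B_R)}=O(R^{d/2+k})$ as $R\to\infty$. If $-d/2\le k<2s$, then \eqref{lin} and scaling show that $\nabla v$ has growth $k-1$. Applying \eqref{lin} to difference quotients, we see that $\partial_iv$, for $i<d$, again satisfies the hypotheses. A function with growth below $-d/2$ is zero. So $v$ is a polynomial in $x_1,\dots,x_{d-1}$, of some degree $j$, with coefficients depending on $x_d$.

The leading coefficients are tangential derivatives of $v$. They are thus one-dimensional solutions of growth $\kappa-j$. Since $\kappa-2<s$, we have $j\le1$. If $j=1$, they are multiples of $(x_d)_+^s$, since $\kappa-1<s+1$. The functions $x_i(x_d)_+^s$ satisfy the hypotheses, as one sees by differentiating \eqref{half} with respect to rotations. Subtracting a combination of them reduces the claim to $d=1$.
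\end{proof}

\section{Proof of Theorem \ref{thm_hom} via a ground state inequality}\label{sec_hom}

Let $u$ be as in Theorem \ref{thm_hom}. In this section $S=\supp\mu$. By Lemmas \ref{lem_reg} and \ref{lem_sol}, $u$ has a second order Taylor expansion at its minimum point $0$. Therefore $\kappa\ge2$, and $u$ is a quadratic form if $\kappa=2$. From now on we write
\begin{equation}
\kappa=2+\lambda,\quad 0<\lambda<2\sigma,\qquad M=D^2u,\qquad w=\Delta u .
\end{equation}
Then $(-\Delta)^\sigma w=-\mu$. We have $\mu\ne0$, since otherwise $u$ would be smooth and homogeneous, hence a nonnegative homogeneous cubic.

Suppose first that $u$ depends only on $x_d$. Then $S$ is a half-space or the hyperplane $\{x_d=0\}$. In the first case Lemma \ref{lem_lio} gives Item 2 of the theorem. In the second case $\mu$ is a multiple of $\delta_0(x_d)$, so $\kappa=2s-1$, and we get Item 3. It remains to show that either $u$ is one-dimensional or Item 4 holds.

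Denote $\Sigma=\{|x|=1\}$ and $\Lambda(t)=t(t+d-2)$. We identify homogeneous functions and measures with their restrictions to $\Sigma$.

\subsection{The Laplacian is a ground state}

\begin{lemma}\label{lem_w}
We have $w\ge0$ everywhere, and $w>0$ outside $S$.
\end{lemma}

\begin{proof}
Let $\nu_R$ be the restriction of $\gamma^{-1}\mu$ to $B_R$, and write $u=\cW*\nu_R+h_R$. By scaling, $\Delta^2h_R=O(R^{\kappa-4})$ on compact sets. Since $\Delta g>0$ away from $0$, letting $R\to\infty$ gives $\Delta w<0$ outside $S$.

Let $G=\{x\in\Sigma:w(x)<0\}$. By Lemma \ref{lem_reg}, $G$ is open and disjoint from $S$, and $\phi=(-w-\epsilon)_+$ is compactly supported in $G$ for $\epsilon>0$. On the cone over $G$, $u$ is nonnegative and strictly superharmonic, hence positive. On $G$ we have
\[
-\Delta_\Sigma u\ge\Lambda(\kappa)u,\qquad -\Delta_\Sigma w\ge\Lambda(\lambda)w .
\]
Test the first inequality with $\phi^2/u$ and the second with $\phi$. This yields
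\[
\Lambda(\kappa)\int_\Sigma\phi^2\le\int_\Sigma|\nabla_\Sigma\phi|^2\le\Lambda(\lambda)\int_\Sigma(\phi^2+\epsilon\phi).
\]
Since $\Lambda(\kappa)>\Lambda(\lambda)$, letting $\epsilon\to0$ shows that $G$ is empty. Finally, $w>0$ outside $S$ because it is strictly superharmonic there.
\end{proof}

Let $Y_l$ be a spherical harmonic of degree $l$. For $0<t<l+2\sigma$, Bochner's relation gives (see \cite{DKK})
\begin{equation}\label{ml}
(-\Delta)^\sigma(r^tY_l)=m_l(t)\,r^{t-2\sigma}Y_l,\qquad
m_l(t)=4^\sigma\frac{\Gamma(\frac{l+d+t}2)\,\Gamma(\frac{l-t}2+\sigma)}{\Gamma(\frac{l+d+t}2-\sigma)\,\Gamma(\frac{l-t}2)} .
\end{equation}
When $t\ge2\sigma$, the left side is understood by analytic continuation in $t$, which commutes with derivatives in $x$. Write $\phi_l$ for the component of degree $l$ of a function $\phi$ on $\Sigma$, and set
\begin{equation}
Q_t(\phi,\psi)=\sum_lm_l(t)\int_\Sigma\phi_l\psi_l,\qquad Q_t(\phi)=Q_t(\phi,\phi).
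\end{equation}
For $0<t<2\sigma$, writing the singular integral for $(-\Delta)^\sigma$ in polar coordinates gives
\begin{equation}\label{Qk}
Q_t(\phi,\psi)=\frac12\iint_{\Sigma\times\Sigma}(\phi(x)-\phi(y))(\psi(x)-\psi(y))k_t(x,y)+m_0(t)\int_\Sigma\phi\psi .
\end{equation}
Here $k_t(x,y)=c\int_0^\infty r^{t+d-1}|x-ry|^{-d-2\sigma}\rd r$ is positive and symmetric.

Locally, $M$ is the sum of a smooth function and $D^2\cW*\nu$, where $\int g*\nu\rd\nu<\infty$. By Plancherel's theorem, $M\in H^\sigma_\loc$ and $\mu\in H^{-\sigma}_\loc$. The same holds on $\Sigma$ by homogeneity. If $\phi\in H^\sigma\cap L^\infty$ and every point is a Lebesgue point of $\phi$, then mollification shows that the duality pairing of $\mu$ with $\phi$ equals $\int\phi\rd\mu$. By Lemma \ref{lem_reg}, this applies to smooth functions of $x$, $\nabla u$ and $M$.

For $e\in\R^d$ define
\begin{equation}
\mathcal D(e)=\sum_{i=1}^dQ_\lambda\big((Me)_i\big)+\int_\Sigma Me\cdot e\rd\mu .
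\end{equation}

\begin{lemma}\label{lem_gs}
We have $\mathcal D(e)\ge0$. If $\mathcal D(e)=0$, then $Me=w\,\xi$ almost everywhere for a constant vector $\xi$.
\end{lemma}

\begin{proof}
Put $w_\epsilon=w+\epsilon$ and $A_\epsilon=Me/w_\epsilon$. By \eqref{Qk},
\[
\sum_iQ_\lambda\big((Me)_i\big)-Q_\lambda\Big(w_\epsilon,\frac{|Me|^2}{w_\epsilon}\Big)
=\frac12\iint w_\epsilon(x)w_\epsilon(y)|A_\epsilon(x)-A_\epsilon(y)|^2k_\lambda(x,y).
\]
On $S$ the matrix $M$ is nonnegative with trace $w$, so $|Me|^2\le w\,Me\cdot e$ there. Consequently
\begin{align*}
Q_\lambda\Big(w_\epsilon,\frac{|Me|^2}{w_\epsilon}\Big)
&=-\int_\Sigma\frac{|Me|^2}{w_\epsilon}\rd\mu+m_0(\lambda)\int_\Sigma\frac{\epsilon|Me|^2}{w_\epsilon}\\
&\ge-\int_\Sigma Me\cdot e\rd\mu+m_0(\lambda)\int_\Sigma\frac{\epsilon|Me|^2}{w_\epsilon}.
\end{align*}
By Lemma \ref{lem_w}, the set $\{w=0\}$ is contained in $S$, so $M=0$ on it. Hence the last integral tends to $0$ with $\epsilon$. Fatou's lemma now gives
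\[
\mathcal D(e)\ge\frac12\iint_{\{w>0\}^2}w(x)w(y)\Big|\frac{Me}{w}(x)-\frac{Me}{w}(y)\Big|^2k_\lambda(x,y),
\]
which proves both statements.
\end{proof}

\subsection{The opposite inequality}

Let $v=\partial_eu$, which has degree $1+\lambda$. Put
\begin{equation}
\tau=1+\lambda-2\sigma=\kappa-(2s-1)\in(-1,1),\qquad m_l=m_l(1+\lambda).
\end{equation}
Since $0<\lambda<2\sigma<2$, formula \eqref{ml} shows that
\begin{equation}\label{signs}
m_1<0,\qquad m_l>0\ \textnormal{ for }l\ge3,\qquad m_2>0\ \textnormal{ if }\tau<0 .
\end{equation}
For the last sign, note that $\tau<0$ implies $\lambda<1$.

\begin{lemma}\label{lem_id}
Assume that $\tau<0$, or that the mean $v_0$ of $v$ vanishes. Then, with norms in $L^2(\Sigma)$,
\begin{align}
\sum_l\big(\Lambda(l)-\Lambda(\tau)\big)m_l\|v_l\|^2&=-\int_\Sigma Me\cdot e\rd\mu\le0,\label{id1}\\
\mathcal D(e)&=\tau\,(d+2\lambda-2\sigma)\,Q_{1+\lambda}(v).\label{id2}
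\end{align}
\end{lemma}

\begin{proof}
The assumption makes \eqref{ml} applicable to every component of $v$. Thus $F=\sum_lm_lr^\tau v_l$ satisfies $\nabla F=(-\Delta)^\sigma\nabla v$ and $-\Delta F=Lv=\partial_e\mu$. Let $\omega$ be a radial test function supported away from $0$. Since $v=0$ on $S$,
\[
\langle-\Delta F,\omega v\rangle=-\int(\omega\,\partial_ev+v\,\partial_e\omega)\rd\mu=-\int\omega\,Me\cdot e\rd\mu .
\]
In polar coordinates this is \eqref{id1}. Next, since $Me=\nabla v$,
\[
\sum_iQ_\lambda\big((Me)_i\big)=\int_\Sigma\nabla v\cdot\nabla F=\sum_l\big(\Lambda(l)+(1+\lambda)\tau\big)m_l\|v_l\|^2 .
\]
Subtract \eqref{id1} and use $(1+\lambda)\tau+\Lambda(\tau)=\tau(d+2\lambda-2\sigma)$ to obtain \eqref{id2}.
\end{proof}

\begin{lemma}\label{lem_plane}
If $\mathcal D(e)\le0$ for all $e$ in a subspace of dimension $d-1$, then $u$ is one-dimensional.
\end{lemma}

\begin{proof}
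For these $e$, Lemma \ref{lem_gs} gives $\nabla\partial_eu=w\,\xi(e)$. If $\xi(e)=0$ for all of them, then $\partial_eu=0$ for all of them, and we are done.

Otherwise fix $e$ with $\xi=\xi(e)\ne0$. Then $\partial_eu$ depends only on $\xi\cdot x$, and so does $w$. For $e'\perp\xi$, the function $\partial_{e'}u$ is therefore harmonic and homogeneous of degree $1+\lambda$. It vanishes unless $\lambda=1$. If $\lambda=1$, the nonzero measure $\mu$ depends only on $\xi\cdot x$ and has degree $3-2s\ne-1$. So $S$ contains a half-space, on which the polynomial $\partial_{e'}u$ vanishes.
\end{proof}

We now finish the proof of Theorem \ref{thm_hom}.

{\bf The case $\tau\ge0$}: The linear condition $v_0=0$ holds for all $e$ in a subspace of dimension at least $d-1$. For these $e$, \eqref{id1} and \eqref{signs} give
\[
\big(\Lambda(2)-\Lambda(\tau)\big)Q_{1+\lambda}(v)\le\sum_{l\ge1}\big(\Lambda(2)-\Lambda(l)\big)m_l\|v_l\|^2\le0 .
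\]
Since $\Lambda(2)>\Lambda(\tau)$, \eqref{id2} shows that $\mathcal D(e)\le0$. By Lemma \ref{lem_plane}, $u$ is one-dimensional.

{\bf The case $\tau<0$}: Here $2<\kappa<2s-1$, so $s>\frac32$. Also $u$ is not one-dimensional, because the degrees $s+1$ and $2s-1$ are too large. For $a\in\R^d$ put
\begin{equation}
w^a=(a\cdot x)\,w-2\sigma\,\partial_au .
\end{equation}
Locally $u=\cW*\nu+h$ with $h$ smooth, and $2\sigma\nabla\cW(x)=-g(x)x$. So $w^a$ equals $-g*((a\cdot y)\nu)$ up to a smooth function. It follows that $(-\Delta)^\sigma w^a+(a\cdot x)\mu$ is smooth and homogeneous of degree $\tau<0$, hence zero. On $S$ we have $v=0$ and $w^a=(a\cdot x)w$. Therefore
\begin{equation}\label{wa}
Q_{1+\lambda}(w^a,v)=0,\qquad Q_{1+\lambda}(w^a)=-\int_\Sigma(a\cdot x)^2w\rd\mu\le0 .
\end{equation}

Let $Z$ be the space of pairs $(e,a)$ for which $\partial_eu+w^a$ has no components of degree $0$ or $1$. These are $d+1$ linear conditions, so $\dim Z\ge d-1$. For $(e,a)\in Z$, \eqref{signs} and \eqref{wa} give
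\[
Q_{1+\lambda}(v)\ge Q_{1+\lambda}(v+w^a)\ge0 .
\]
Hence $\mathcal D(e)\le0$ by \eqref{id2}. In view of Lemma \ref{lem_plane}, the projection $(e,a)\mapsto e$ cannot be injective on $Z$. So $Z$ contains a pair $(0,a)$ with $a\ne0$, say $a=e_d$. By \eqref{signs} and \eqref{wa}, $w^a=0$. This has two consequences. First, $x_d\mu=0$, so $\mu=\mu'\otimes\delta_0(x_d)$. Second, $2\sigma\partial_du=x_dw$, so $u>0$ for $x_d\ne0$ by Lemma \ref{lem_w}.

Let $u'$ be the restriction of $u$ to $\{x_d=0\}$, and let $s'=s-\frac12\in(1,\frac32)$. On $\R^{d-1}$, $\cW$ is a positive multiple of the fundamental solution of $(-\Delta)^{s'}$. So for a suitable $c>0$, $(-\Delta)^{s'}u'-c\mu'$ is smooth and homogeneous of degree $\kappa-2s'<0$, hence zero. Thus $u'$ satisfies the hypotheses of the theorem in dimension $d-1$ with order $s'$, and $u'\not\equiv0$ since $\mu'\ne0$.

As $\kappa>2>2s'-1$, the function $u'$ is one-dimensional. This follows from the previous case if $d\ge3$, and is trivial if $d=2$. Since $s'<\frac32$, $u'$ is a multiple of $(x_1)_+^{s'+1}$ after an orthogonal transformation. This is Item 4. \qed

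\section{Improvement of flatness}\label{sec_flat}

Fix exponents $1+s<\kappa<\kappa'<2s$, and put
\[
\beta=\kappa-1-s,\qquad \theta=\frac{\kappa'-1-s}{\beta}>1,\qquad p=(x_d)_+^{1+s}.
\]
We say that $u$ is \emph{$\epsilon$-flat} if it is a solution in $B_{1/\epsilon}$ with
\begin{equation}
\|u-p\|_{\kappa'}\le\epsilon,\qquad\|f\|_{L^\infty}\le\epsilon^\theta .
\end{equation}
As before, $S=\supp\mu$.

\begin{lemma}\label{lem_comp}
Let $u_n$ be $\epsilon_n$-flat, with $\epsilon_n\to0$.
\begin{enumerate}
\item For large $n$, any given compact subset of $\{x_d>0\}$ is disjoint from $S_n$, and any given compact subset of $\{x_d<0\}$ is contained in $S_n$.
\item A subsequence of $v_n=(u_n-p)/\epsilon_n$ converges in $L^2_\loc$ to a function $(x_d)_+^s(c_0+c_1x_1+\dots+c_dx_d)$, with $|c_i|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Item 1}: By Lemma \ref{lem_sol}, $u_n$ is bounded in $C^{1,1}_\loc$ and converges locally uniformly to $p$. This gives the first claim.

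For the second claim we use an energy iteration of De Giorgi type. Fix a ball $B_r(z)\Subset\{x_d<0\}$, on which the constants below may depend. Put $Y(t)=\int_{B_t(z)}u_n$, and take an adapted pair centered at $z$ for $r/2\le t<t'\le r$. The function $(1-\psi)u_n$ is nonnegative and close to $p$ on a fixed ball in $\{x_d>0\}$. So for large $n$, \eqref{kernel} gives
\begin{equation}\label{push}
L((1-\psi)u_n)-f_n\ge c\quad\textnormal{on }\supp\phi .
\end{equation}
Hence $L(\psi u_n)\le\mu_n-c$ there. Since $u_n=0$ on $S_n$, \eqref{cac} yields
\[
cY(t)\le-\langle L(\psi u_n),\phi^2u_n\rangle\le C(t'-t)^{-m}\|\psi u_n\|_{H^\sigma}^2 .
\]
The Lipschitz bound gives $u_n\le CY(t')^{1/(d+1)}$ on $B_{t'}(z)$. Therefore $\|\psi u_n\|_{L^2}^2\le CY(t')^{1+1/(d+1)}$. Moreover,
\[
\|\nabla(\psi u_n)\|_{L^2}^2=\int u_n^2|\nabla\psi|^2-\int\psi^2u_n\Delta u_n\le C(t'-t)^{-2}Y(t').
\]
By interpolation,
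\[
Y(t)\le C(t'-t)^{-m}Y(t')^{1+\frac{1-\sigma}{d+1}} .
\]
Since $Y(r)\to0$, iterating along radii decreasing to $r/2$ (see \cite[Lemma 7.1]{Giu}) gives $Y(r/2)=0$ for large $n$. Then $u_n=0$ in $B_{r/2}(z)$, and $\mu_n=Lu_n-f_n\ge c$ there by \eqref{kernel}, as in \eqref{push}.

{\bf Item 2}: By \eqref{half}, $Lp\ge0$ and $p\,Lp=0$. Hence
\[
(u_n-p)(\mu_n-Lp)=-u_nLp-p\,\mu_n\le0 .
\]
Fix $R\ge1$ and a cutoff $\chi$ equal to $1$ on $B_{3R}$. In $B_{2R}$, the distribution $L(\chi v_n)$ differs from $(\mu_n-Lp)/\epsilon_n$ by a function which is bounded uniformly in $n$. By Item 2 of Lemma \ref{lem_cac}, $v_n$ is bounded in $H^s(B_R)$. So a subsequence converges in $L^2_\loc$ and in $\cL$ to some $v\in H^s_\loc$ with $\|v\|_{\kappa'}\le1$. By Item 1 and $f_n/\epsilon_n\to0$, we have $v=0$ in $\{x_d<0\}$ and $Lv=0$ in $\{x_d>0\}$. Lemma \ref{lem_lio} finishes the proof.
\end{proof}

\begin{lemma}\label{lem_step}
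There are $\eta,\epsilon_0\in(0,\frac14)$ with the following property. Let $u$ be $\epsilon$-flat with $\epsilon\le\epsilon_0$, and let $z\in\partial S\cap\overline{B_1}$. Then there are $a>0$, a rotation $O$ and a point $z'$ such that
\[
|a-1|+|O-I|+|z'_d|\le C\epsilon,\qquad|z-z'|\le\eta,
\]
and $u(z'+\eta Ox)/(a\eta^{1+s})$ is $\eta^\beta\epsilon$-flat.
\end{lemma}

\begin{proof}
The limits in Lemma \ref{lem_comp} are the first variations at $p$ of the family $p'=a(x\cdot e-t)_+^{1+s}$, $|e|=1$. So for any given $\eta$ and all sufficiently small $\epsilon$, we have $|z_d|\le\eta/2$, and there is $p'$ with
\[
|a-1|+|e-e_d|+|t|\le C\epsilon,\qquad\|u-p'\|_{L^2(B_4)}\le\eta^{\kappa'+d/2}\epsilon .
\]
Here $C$ does not depend on $\eta$. Let $z'$ be the projection of $z$ onto $\{x\cdot e=t\}$, and choose $O$ with $Oe_d=e$ and $|O-I|\le C\epsilon$. Then
\[
\Big(\fint_{B_R(z')}|u-p'|^2\Big)^{1/2}\le C\epsilon R^{\kappa'}\quad\textnormal{for all }R\ge\eta .
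\]
For $R\le1$ this follows from the last estimate. For $R\ge1$ it follows from flatness and $|p-p'|\le C\epsilon(1+|x|)^{1+s}$.

The rescaled function is thus within $C\eta^{\kappa'-1-s}\epsilon$ of $p$ in $\|\cdot\|_{\kappa'}$. Its forcing is at most $2\eta^\sigma\epsilon^\theta$, and its domain contains $B_{1/(\eta^\beta\epsilon)}$ if $\eta$ is small. It suffices to choose $\eta$ with $C\eta^{\kappa'-\kappa}\le1$ and $2\eta^{2s-\kappa'}\le1$, and then to choose $\epsilon_0$.
\end{proof}

\begin{proposition}\label{prop_flat}
There is $\epsilon_1>0$ such that the following holds for every $\epsilon_1$-flat $u$. In $B_{1/2}$, the set $S$ is the region below a $C^{1,\beta}$ graph, and $\mu$ is a function. There is a positive H\"older continuous function $a$ on $\partial S\cap\overline{B_1}$ such that, for $x$ in the interior of $S\cap B_{1/4}$,
\begin{equation}\label{dens}
\mu(x)=c_s\,a(z)\,t^{-\sigma}+O(t^{\beta-\sigma}).
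\end{equation}
Here $t=\dist(x,\partial S)$, and $z$ is a nearest point of $\partial S$.
\end{proposition}

\begin{proof}
Let $\epsilon=\epsilon_1$ and $z\in\partial S\cap\overline{B_1}$. After each application of Lemma \ref{lem_step}, the rescaled point $z$ again lies in $\overline{B_1}$, so the lemma can be iterated. In the original variables we obtain approximations $a_k((x-z_k)\cdot n_k)_+^{1+s}$ at the scales $\eta^k$, with $|n_k|=1$, $|z_k-z|\le\eta^k$ and
\[
|a_{k+1}-a_k|+|n_{k+1}-n_k|+\eta^{-k}|(z_{k+1}-z_k)\cdot n_k|\le C\epsilon\,\eta^{k\beta}.
\]
The numbers $t_k=(z_k-z)\cdot n_k$ tend to $0$ and satisfy $|t_{k+1}-t_k|\le C\epsilon\,\eta^{k(1+\beta)}$. Summing these estimates, we find $p_z=a(z)((x-z)\cdot n(z))_+^{1+s}$ with $|a(z)-1|+|n(z)-e_d|\le C\epsilon$ and
\begin{equation}\label{exp}
\Big(\fint_{B_R(z)}|u-p_z|^2\Big)^{1/2}\le C\epsilon R^\kappa,\qquad0<R\le6 .
\end{equation}

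Let $z'$ be another such point, and let $R=2|z-z'|$. Both $p_z$ and $p_{z'}$ are comparable to $R^{1+s}$ on the ball of radius $R/8$ centered at $z+\frac34Rn(z)$. There their $(1+s)$-th roots are affine. Comparing these roots by means of \eqref{exp} gives
\[
|a(z)-a(z')|+|n(z)-n(z')|+\frac{|(z'-z)\cdot n(z)|}{|z'-z|}\le C\epsilon|z-z'|^\beta .
\]
In particular, each vertical line meets $\partial S\cap\overline{B_1}$ at most once. By Item 1 of Lemma \ref{lem_comp}, each vertical segment in the cylinder $\{|x-x_de_d|\le\frac12,\ |x_d|\le\frac12\}$ runs from $S$ to its complement. So in this cylinder $S$ is a subgraph. The last inequality shows that the graph is $C^{1,\beta}$, with normal $n$.

Testing \eqref{obs} with a bump function and using \eqref{exp}, we get $\mu(B_R(z))\le CR^{d-\sigma}$. Since $\sigma<1$, $\mu$ does not charge the graph. Finally, for $x$ as in \eqref{dens} we have $x=z-tn(z)$, and both $u$ and $p_z$ vanish in $B_t(x)$. By \eqref{kernel} and \eqref{half},
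\[
\mu(x)=c_s\,a(z)\,t^{-\sigma}+c_*\int_{|y-x|>t}\frac{(u-p_z)(y)}{|x-y|^{d+2s}}\rd y-f(x).
\]
By \eqref{exp} and flatness, the integral is $O(t^{\kappa-2s})=O(t^{\beta-\sigma})$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

We first determine which cones can carry a global solution. The solution is not assumed to be homogeneous.

\begin{lemma}\label{lem_cone}
Let $\cC$ be a cone which is not contained in a hyperplane. Let $u\not\equiv0$ be a global solution with $u\le C(1+|x|)^\kappa$ for some $\kappa<2s$, and assume
\begin{equation}\label{cone}
\supp\mu\subset\cC\subset\{u=0\}.
\end{equation}
Then, after a rotation, $\cC=\{x_d\le0\}$ and $u$ is a multiple of $(x_d)_+^{1+s}$.
\end{lemma}

\begin{proof}
Fix $\kappa'\in(\max\{\kappa,0\},2s)$. Let $\cF$ be the set of global solutions $v$ which satisfy \eqref{cone} and
\[
\int_{B_1}v=1,\qquad v(Rx)\le R^{\kappa'}v(x)\quad\textnormal{for all }R\ge1,\ x\in\R^d .
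\]
Condition \eqref{cone} is preserved by dilations and by positive combinations. So $\cF$ is convex, and it contains a multiple of $\int_1^\infty u(Rx)R^{-\kappa'-1}\rd R$. By Lemma \ref{lem_sol}, $\cF$ is compact under locally uniform convergence.

The map $v\mapsto v(2\,\cdot)/\int_{B_1}v(2x)\rd x$ sends $\cF$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point $v$. Then $v(2x)=2^kv(x)$ for some $k\le\kappa'$, and $k\ge2$ because $v\le C|x|^2$ near $0$. The function
\[
\bar v(x)=\int_1^2v(Rx)R^{-k-1}\rd R
\]
is a nonzero global solution. It is homogeneous of degree $k$ and satisfies \eqref{cone}. In Items 1, 3 and 4 of Theorem \ref{thm_hom}, the zero set is contained in a hyperplane. So $\bar v$ is as in Item 2, and \eqref{cone} forces $\cC=\{x_d\le0\}$.

Lemma \ref{lem_lio} now applies to $u$. Since $u\in C^{1,1}_\loc$ and $s<2$, only the term $(x_d)_+^{1+s}$ can appear.
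\end{proof}

Now let $x_0=0$, let $u$ be the compactly supported solution \eqref{cut}, and let $\mu=\gamma\rho$. Constants may depend on $u$ from here on.

\begin{lemma}\label{lem_nd}
Under the hypotheses of Theorem \ref{thm_main}, either $\rho(B_r)=o(r^d)$, or there is $\epsilon>0$ such that $|x|^{-\kappa}u(x)$ is unbounded near $0$ for every $\kappa\in(2s-\epsilon,2s)$.
\end{lemma}

\begin{proof}
There is $c>0$ such that $B_r\setminus S$ contains a ball of radius $cr$ for all small $r$. Otherwise some blow-up would contain $B_1$, and being a cone, it would be $\R^d$. Let $\varphi_r\ge0$ be a rescaled standard bump function supported in this ball, with integral $1$. Then
\begin{equation}\label{vac}
\int u\,L\varphi_r=\int f\varphi_r,\qquad|L\varphi_r(y)|\le C(r+|y|)^{-d-2s}.
\end{equation}
Put $I(r)=\int_{|y|>r}u(y)|y|^{-d-2s}\rd y$.

Suppose $I(0)<\infty$. By \eqref{kernel} and dominated convergence, \eqref{vac} gives $c_*I(0)=f(0)$ in the limit $r\to0$. Apply the same limit to a bump function $\psi_r\ge cr^{-d}\chi_{B_r}$ centered at $0$, with integral $1$. We get $\int\psi_r\rd\mu\to c_*I(0)-f(0)=0$. So $\rho(B_r)=o(r^d)$.

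Suppose $I(0)=\infty$. By \eqref{kernel}, $L\varphi_r(y)\ge c|y|^{-d-2s}$ for $|y|\ge2r$. So \eqref{vac} gives $r_0$ and $C_1$ such that
\begin{equation}\label{Ir}
0<I(r)\le C_1r^{-d-2s}\int_{B_r}u\quad\textnormal{for }0<r\le r_0 .
\end{equation}
Let $0<\epsilon<1$, and assume $r^\epsilon I(r)\to0$ as $r\to0$. Choose $r\in(0,r_0]$ maximizing $r^\epsilon I(r)$. Then $I(t)\le(r/t)^\epsilon I(r)$ for $t\le r$, and
\[
\int_{B_r}u=(d+2s)\int_0^rt^{d+2s-1}\big(I(t)-I(r)\big)\rd t\le\frac{\epsilon}{d+2s-\epsilon}\,r^{d+2s}I(r).
\]
This contradicts \eqref{Ir} if $\epsilon$ is small. For such $\epsilon$, $r^\epsilon I(r)$ does not tend to $0$. Hence $u$ is not $O(|x|^\kappa)$ for any $\kappa\in(2s-\epsilon,2s)$.
\end{proof}

Assume that Item 1 of Theorem \ref{thm_main} fails, and let $\beta<\sigma$ be given. Choose $\kappa<\kappa'<2s$ with $\kappa>2s-\epsilon$ and $\kappa\ge1+s+\beta$. Put $N(r)=\sup_{B_r}u$. By Lemma \ref{lem_nd}, $\sup_{R\ge r}R^{-\kappa}N(R)\to\infty$ as $r\to0$. The radii at which these suprema are attained give a sequence $r_k\to0$ with
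\[
N(r_k)\ge r_k^\kappa,\qquad N(Rr_k)\le R^\kappa N(r_k)\quad\textnormal{for }R\ge1 .
\]
The functions $u_k(x)=u(r_kx)/N(r_k)$ are solutions in balls exhausting $\R^d$. Their forcings are $O(r_k^{2s-\kappa})$. Along a subsequence, $u_k$ converges locally uniformly to a global solution $u_\infty$ with $\sup_{B_1}u_\infty=1$ and $u_\infty\le(1+|x|)^\kappa$. We may also assume that $S/r_k$ converges to a blow-up $\cC$. Then \eqref{cone} holds for $u_\infty$.

By hypothesis, $\cC$ is a cone which is not contained in a hyperplane. Lemma \ref{lem_cone} gives $u_\infty=(x_d)_+^{1+s}$ after a rotation. Since $\kappa'>\kappa$, we have $\|u_k-u_\infty\|_{\kappa'}\to0$. So $u_k$ is $\epsilon_1$-flat for large $k$, and Proposition \ref{prop_flat} applies to it. In the interior of $S$, the density $\gamma\rho=Lu-f$ is continuous by \eqref{kernel}. Together with \eqref{dens}, this proves Item 2.

Finally, Item 2 implies that $\rho(B_r)$ is comparable to $r^{d-\sigma}$. So the two alternatives exclude each other. \qed

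\end{document}
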